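\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\kk}{\mathbf k}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\mult}{\operatorname{mult}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Local positivity of line bundles at very general points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Seshadri constant of a nef and big line bundle at a very general point of a complex projective variety of dimension $n$ is at least $(n!)^{-1/n}$. This improves the bound $1/n$ of Ein, K\"uchle and Lazarsfeld by a factor that tends to $e$. We also determine, up to a factor smaller than $1.89$ in every dimension, the best constant in their numerical criterion and the threshold below which a small Seshadri constant forces a fibration.
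\end{abstract}

\maketitle

\section*{Introduction}

The Seshadri constant $\eps(L;x)$, introduced by Demailly \cite{demailly}, measures the positivity of an ample line bundle $L$ near a smooth point $x$. Geometrically, it is the infimum of the ratios between the degree of a curve through $x$ and its multiplicity at $x$. Numerically, it is the largest multiple of the exceptional divisor that can be subtracted from $L$ on the blow-up at $x$ without leaving the nef cone. In terms of sections, it is the rate at which the powers of $L$ separate jets at $x$.

Examples of Miranda show that $\eps(L;x)$ can be arbitrarily small at special points. At very general points, Ein and Lazarsfeld \cite{el} proved that $\eps(L;x)\ge1$ on surfaces. Ein, K\"uchle and Lazarsfeld \cite{ekl} obtained the bound $1/n$ in dimension $n$ and conjectured the bound $1$. Their estimate was raised to $(3n+1)/(3n^2)$ by Nakamaye \cite{nak05}, to $1/2$ on threefolds by Cascini and Nakamaye \cite{cn}, and to $(n+1)^{1/n-1}$ by Balla\"y \cite{ballay}, who used the successive minima of Ambro and Ito \cite{ai}. All of these bounds that apply in arbitrary dimension are asymptotic to $1/n$. In a related direction, Nakamaye \cite{nak03} and Hwang and Keum \cite{hk} showed that a variety whose Seshadri constants are small compared with its volume is fibred by subvarieties of small degree.

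Here we study how closely the Seshadri constant at a very general point is controlled by the degrees of subvarieties. Our main result, Theorem \ref{main}, gives a fibration whose fibres $F$, of some dimension $d\ge1$, satisfy
$$
\left(\frac{L^d\cdot F}{d!}\right)^{1/d}\le\eps(L;x)\le (L^d\cdot F)^{1/d}
$$
for very general $x$. It follows that $\eps(L;x)\ge(n!)^{-1/n}$, which is asymptotic to $e/n$, see Corollary \ref{bound}.

We then show, in Theorem \ref{optimal}, that the factorial is necessary up to an exponential factor. This determines the best constant in the numerical criterion of \cite{ekl}, Corollary \ref{cn}, and the best threshold in the fibration theorem, Corollary \ref{hn}, up to the factor $e\log2<1.89$. In particular both have order exactly $1/n$. We do not determine their exact values, and we do not obtain the conjectured bound $1$. Our examples show that a bound of larger order than $1/n$ cannot follow from the inequalities $L^{\dim V}\cdot V\ge1$ alone.

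The main tool is reduction modulo $p$, which takes the place of the differentiation lemma of \cite{ekl}. When curves of high multiplicity connect the variety, the sections of a line bundle of small degree on these curves remain independent over the field of $p$-th powers. Chains of curves were already used in \cite{ekl}, following work of Campana, Koll\'ar, Miyaoka, Mori and Nadel on Fano manifolds. Linear combinations with $p$-th powers as coefficients are familiar from Stepanov's method \cite{bombieri}. Frobenius powers were applied to Seshadri constants by Musta\c t\u a and Schwede \cite{ms}, and an argument in characteristic $p$ also bounds a Seshadri constant in the proof of canonical non-vanishing surveyed in \cite{cp}.

Section \ref{prelim} recalls the known numerical criterion and introduces the families of curves that we use. In Section \ref{main section} we state and prove Theorem \ref{main}. Section \ref{other} contains the examples, together with the applications to fibrations and to adjoint linear systems.

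\section{Known results and basic constructions}\label{prelim}

Varieties are reduced and irreducible. They are defined over $\CC$ unless another algebraically closed field is specified. A property holds at a \emph{very general} point if it holds outside a countable union of proper closed subsets.

\subsection{Seshadri constants}
Let $L$ be a nef line bundle on a projective variety $X$ of dimension $n\ge1$. The \emph{Seshadri constant} of $L$ at $x\in X$ is
$$
\eps(L;x):=\inf_{C\ni x}\frac{L\cdot C}{\mult_xC},
$$
where $C$ runs over the irreducible curves through $x$. By \cite[Proposition 5.1.9]{pag}, every subvariety $V\ni x$ of dimension $d\ge1$ satisfies
\begin{equation}\label{upper}
\eps(L;x)\le (L^d\cdot V)^{1/d}.
\end{equation}

\begin{conjecture}[{\cite{ekl}, \cite[Conjecture 5.2.4]{pag}}]\label{conj}
If $L$ is nef and big, then $\eps(L;x)\ge1$ for very general $x\in X$.
\end{conjecture}

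The bound $1/n$ comes from the following partial converse to \eqref{upper}.

\begin{theorem}[{\cite[Theorem 3.1]{ekl}}]\label{ekl}
Let $\cB\subset X$ be a countable union of proper closed subsets and let $\alpha>0$. Assume that $L^d\cdot V\ge(d\alpha)^d$ for every subvariety $V\not\subset\cB$ of dimension $d\ge1$. Then $\eps(L;x)\ge\alpha$ for very general $x$.
\end{theorem}

\begin{definition}\label{def cn}
Let $c_n$ be the largest number with the following property. For all $X$, $L$, $\cB$ and $\alpha$ as above, if $L^d\cdot V\ge\alpha^d$ for every subvariety $V\not\subset\cB$ of dimension $d\ge1$, then $\eps(L;x)\ge c_n\alpha$ for very general $x$.
\end{definition}

Theorem \ref{ekl} and the example of $\PP^n$ give $1/n\le c_n\le1$.

By a \emph{fibration} of $X$ of relative dimension $d\ge1$ we mean a morphism from a dense open subset $U\subset X$ whose non-empty fibres are irreducible of dimension $d$, and whose fibre closures in $X$ form a flat family. We refer to these closures as the \emph{fibres}. The case $d=n$, in which the only fibre is $X$, is allowed.

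\subsection{Pointed families of curves}
In this subsection $X$ is a projective variety over any algebraically closed field.

\begin{definition}\label{family}
A \emph{pointed family of multiplicity $m\ge1$} on $X$ consists of
\begin{enumerate}
\item a non-empty smooth scheme $T$ of finite type, not necessarily connected, and a smooth morphism $g\colon T\to X$;
\item a smooth projective morphism $\pi\colon\cC\to T$ whose fibres $\cC_t$ are connected curves, with sections $\sigma_1,\dots,\sigma_m$, not necessarily distinct;
\item a morphism $b\colon\cC\to X$, non-constant on each $\cC_t$, that coincides with $a:=g\circ\pi$ on the subscheme $D:=\sigma_1(T)+\dots+\sigma_m(T)$.
\end{enumerate}
The family has \emph{$L$-degree} $\delta$ if $b^*L$ has degree $\delta$ on every $\cC_t$.
\end{definition}

Thus $b$ contracts the divisor $D_t\subset\cC_t$, of degree $m$, to the point $g(t)$.

Let $\cC^\circ\subset\cC$ be the open set on which $b$ is smooth. Since $b\circ\sigma_1=g$, this set contains $\sigma_1(T)$. In particular it is dense in $\cC$, in every characteristic. For $r\ge1$, the space of \emph{chains of length $r$} is the fibre product
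$$
Z_r:=\{(z_1,\dots,z_r)\in(\cC^\circ)^r:\ b(z_i)=a(z_{i+1})\ \text{ for } 1\le i<r\}.
$$
The projections $z_i\colon Z_r\to\cC$ are smooth, because $a$ and $b$ are smooth on $\cC^\circ$. Hence $Z_r$ is smooth, and so are the two endpoint maps
$$
u:=a\circ z_1,\qquad v:=b\circ z_r .
$$

\begin{definition}
A pointed family is \emph{connecting} if $(u,v)\colon Z_r\to X\times X$ has dense image for some $r$.
\end{definition}

\section{Seshadri constants at very general points}\label{main section}

The Seshadri constant at a very general point can be read from the degree of a single fibration, in the following sense.

\begin{theorem}[Seshadri constants and fibrations]\label{main}
Let $L$ be a nef line bundle on a complex projective variety $X$ of dimension $n\ge1$. There is a fibration of $X$, of some relative dimension $1\le d\le n$, whose fibres $F$ satisfy
\begin{equation}\label{main inequality}
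\left(\frac{L^d\cdot F}{d!}\right)^{1/d}\le\eps(L;x)\le(L^d\cdot F)^{1/d}
\end{equation}
for very general $x\in X$.
\end{theorem}

A fibre through a very general point is not contained in $\cB$. Therefore $d^d$ can be replaced by $d!$ in Theorem \ref{ekl}.

\begin{corollary}[Numerical criterion]\label{criterion}
Let $\cB\subset X$ be a countable union of proper closed subsets and let $\alpha>0$. Assume that
$$L^d\cdot V\ge d!\,\alpha^d$$
for every subvariety $V\not\subset\cB$ of dimension $d\ge1$. Then $\eps(L;x)\ge\alpha$ for very general $x$.
\end{corollary}

\begin{corollary}[Uniform lower bound]\label{bound}
If $L$ is a nef and big line bundle on a complex projective variety of dimension $n$, then for very general $x$
$$
\eps(L;x)\ge\frac1{\sqrt[n]{n!}}.
$$
\end{corollary}

\begin{proof}
Write $kL\sim H+E$ with $k>0$, $H$ ample and $E$ effective. If $V\not\subset\operatorname{Supp}E$, then $L|_V$ is nef and big, so $L^d\cdot V\ge1$. The sequence $(d!)^{1/d}$ is increasing, hence Corollary \ref{criterion} applies with $\alpha=(n!)^{-1/n}$.
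\end{proof}

\begin{remark}
One has $(n!)^{-1/n}\ge2/(n+1)$, and $(n!)^{-1/n}\sim e/n$. For $n=3,4,10$ the values are about $0.550$, $0.452$ and $0.221$. The bounds of \cite{cn} and \cite{ballay} in these dimensions are $0.5$ and about $0.299$ and $0.116$.
\end{remark}

In the next two examples Corollary \ref{criterion} gives the best possible bound.

\begin{example}
Let $X=(\PP^1)^n$ and $L=\mathcal O(1,\dots,1)$. The class $L^d/d!$ is integral, so $L^d\cdot V\ge d!$ for all $V$. Corollary \ref{criterion} gives $\eps(L;x)\ge1$, and equality is attained on the coordinate lines. Theorem \ref{ekl} gives only $(n!)^{1/n}/n$, which tends to $1/e$.
\end{example}

\begin{example}
For an ample line bundle $L$ on an abelian variety the class $L^d/d!$ is again integral. We recover Nakamaye's bound $\eps(L;x)\ge1$, see \cite[Remark 1.8]{ekl}, which is attained on products of elliptic curves.
\end{example}

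\subsection{Auxiliary lemmas}
We first pass from individual curves to pointed families, as in \cite[(3.3), (3.4)]{ekl}. Let $\lambda(L)$ be the infimum of $\delta/m$ over all pointed families on $X$, where $\delta$ is the $L$-degree and $m$ the multiplicity.

\begin{lemma}\label{countable}
For very general $x\in X$ we have $\eps(L;x)\ge\lambda(L)$. In particular $\lambda(L)$ is finite.
\end{lemma}

\begin{proof}
Consider the data $(C,\nu,q_1,\dots,q_m)$, where $C$ is a smooth connected projective curve, $q_j\in C$, and $\nu\colon C\to X$ is a non-constant morphism that is constant on the subscheme $q_1+\dots+q_m$. In a family this subscheme is finite and flat over the base, so the last condition defines a closed subscheme of the base. By the existence of Hilbert schemes, all such data occur in countably many families that satisfy (2) and (3) of Definition \ref{family}, with $T$ a variety and $g=b\circ\sigma_1$.

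Take $x$ outside the closures of those images $g(T)$ that are not dense. Let $\bar C\ni x$ be an irreducible curve, with normalization $\nu\colon C\to\bar C$. The divisor $\nu^{-1}(x)$ has degree $m=\mult_x\bar C$, see \cite[Section 4.3]{fulton}. The resulting datum lies in a family for which $g$ is dominant. After shrinking $T$, generic smoothness turns it into a pointed family of multiplicity $m$ and $L$-degree $L\cdot\bar C$. Hence $L\cdot\bar C/\mult_x\bar C\ge\lambda(L)$.
\end{proof}

The next lemma is a form of the quotient construction of Campana and Koll\'ar, see \cite[Section IV.4]{kollar} and \cite[Proposition 1.8]{cp}. We give a proof because we need the restricted families to be connecting in the sense defined above.

\begin{lemma}\label{quotient}
Given a pointed family on a complex projective variety $X$, there is a fibration of $X$ such that every fibre $F$ carries a connecting pointed family of the same multiplicity and the same $L$-degree.
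\end{lemma}

\begin{proof}
Among all components of all the spaces $Z_r$, choose one, $Z\subset Z_r$, for which the closure $\Gamma\subset X\times X$ of $(u,v)(Z)$ has the largest dimension. Write $\dim\Gamma=n+d$. Since $b$ is non-constant on the curves $\cC_t$, we have $d\ge1$.

Choose a dense open subset $\Gamma^\circ\subset\Gamma$ that is contained in $(u,v)(Z)$ and on which the first projection to $X$ is smooth. Replace $Z$ by the preimage of $\Gamma^\circ$. We regard the fibres $\Gamma^\circ_x\subset\Gamma_x$ of the first projection as subsets of $X$. The set $U:=u(Z)\cap v(Z)$ is open and dense in $X$.

\medskip
Step (1). We claim that
\begin{equation}\label{one more step}
b(\cC_t)\subset\Gamma_{u(z)}\qquad\text{for all } z\in Z \text{ and } t\in T \text{ with } g(t)=v(z).
\end{equation}
Let $S$ be the component of the smooth scheme $Z\times_{v,X,g}T$ that contains $(z,t)$. It is smooth over $Z$, so it dominates $Z$. The scheme $S\times_T\cC$ is irreducible, and its dense open subset $S\times_T\cC^\circ$ lies in $Z_{r+1}$. Hence the closure of its image under $(u,b)$ is irreducible of dimension at most $n+d$. Using the section $\sigma_1$ we see that this closure contains $\Gamma$. It is therefore equal to $\Gamma$, which proves \eqref{one more step}.

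\medskip
Step (2). Fix $y\in U$, write $y=v(z)$ and put $x=u(z)$. The scheme $\Gamma_x$ is smooth of dimension $d$ along $\Gamma_x^\circ$. Let $F$ be its unique component through $y$, and put $F^\circ:=F\cap\Gamma_x^\circ$. If $g(t)\in F^\circ$, then by \eqref{one more step} the irreducible curve $b(\cC_t)$ lies in $\Gamma_x$. It passes through $g(t)$, which lies on no component of $\Gamma_x$ other than $F$. So $b(\cC_t)\subset F$. As $a$ is smooth, $a^{-1}(F^\circ)$ is dense in $a^{-1}(F)$, and we obtain
\begin{equation}\label{stable}
b(a^{-1}(F))\subset F.
\end{equation}
In other words, a chain that starts in $F$ stays in $F$.

For $y'\in F\cap U$, the set $\Gamma^\circ_{y'}$ is non-empty of dimension $d$, and it consists of endpoints of chains that start at $y'$. By \eqref{stable},
\begin{equation}\label{dense}
F=\overline{\Gamma^\circ_{y'}}\qquad\text{for all } y'\in F\cap U.
\end{equation}
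Thus the subvarieties $F_y:=\overline{\Gamma_y^\circ}$, for $y\in U$, are irreducible of dimension $d$, and $F_{y'}=F_y$ if and only if $y'\in F_y$. Over a smaller dense open set, $\Gamma\to X$ is flat with fibres $F_y$. There the morphism $y\mapsto[F_y]$ to the Hilbert scheme of $X$ is a fibration with fibres $F_y$.

\medskip
Step (3). Let $F_{\rm sm}$ be the smooth locus of $F$. By \eqref{stable}, restriction to $T_F:=g^{-1}(F_{\rm sm})$ gives a pointed family $\cC_F\to T_F$ on $F$, with the same multiplicity and $L$-degree. It remains to show that it is connecting.

Put $W:=Z\cap u^{-1}(F)$. By \eqref{dense}, the image $(u,v)(W)$ is dense in $F\times F$. For each $i$, the set $W$ is contained in $W_i:=Z\cap(a\circ z_i)^{-1}(F)$, by \eqref{stable}. Both $W$ and $W_i$ have pure codimension $n-d$ in $Z$, so the generic points of $W$ are generic points of $W_i$. The smooth morphism $z_i\colon W_i\to a^{-1}(F)$ sends them to generic points of $a^{-1}(F)$, and these lie in $\cC_F^\circ$. Hence a dense open subset of $W$ consists of chains of the family on $F$, and this family is connecting.
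\end{proof}

\begin{lemma}\label{invariant}
Consider a connecting pointed family on a projective variety $X$ over an algebraically closed field $\kk$. If $f\in\kk(X)$ satisfies $a^*f=b^*f$ on every component of $\cC$, then $f\in\kk$.
\end{lemma}

\begin{proof}
Let $Z$ be a component of some $Z_r$ that dominates $X\times X$. Each $z_i$ maps $Z$ dominantly to a component of $\cC$. So the following equalities hold in $\kk(Z)$:
$$
u^*f=z_1^*a^*f=z_1^*b^*f=z_2^*a^*f=\dots=z_r^*b^*f=v^*f.
$$
Hence $f(x)=f(y)$ for general $(x,y)\in X\times X$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The central step is the following bound on the number of sections in positive characteristic.

\begin{theorem}\label{frobenius}
Let $X$ be a projective variety of dimension $n$ over an algebraically closed field $\kk$ of characteristic $p>0$, and let $M$ be a line bundle on $X$. Assume that $X$ carries a connecting pointed family of multiplicity $m$ and $M$-degree less than $pm$. Then
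$$h^0(X,M)\le p^n.$$
\end{theorem}

\begin{proof}
Put $K=\kk(X)$, so that $[K:K^p]=p^n$. The space of rational sections of $M$ is a vector space of dimension $p^n$ over $K^p$. It is therefore enough to show that a $\kk$-basis of $H^0(X,M)$ is linearly independent over $K^p$.

Suppose that it is not, and let $s_1,\dots,s_N$ be a minimal dependent subset. Then $s_2,\dots,s_N$ are independent over $K^p$, and there is a relation
\begin{equation}\label{relation}
\sum_{j=1}^Nf_j^ps_j=0,\qquad f_j\in K,\quad f_1=1.
\end{equation}

Let $t\in T$ be a closed point such that all the $f_j$ are regular at $x=g(t)$. Consider the global section
$$
s_t:=\sum_{j=1}^Nf_j(x)^ps_j\in H^0(X,M).
$$
By \eqref{relation}, near $x$ we have
$$
s_t=\sum_{j=1}^N\bigl(f_j(x)-f_j\bigr)^ps_j .
$$
Since $b$ contracts the scheme $D_t$ to $x$, the pull-back of each function $f_j(x)-f_j$ to $\cC_t$ vanishes on $D_t$. Hence the pull-back of $s_t$ to $\cC_t$ vanishes on the divisor $pD_t$. This divisor has degree $pm>\deg(b^*M|_{\cC_t})$, so the pull-back of $s_t$ to $\cC_t$ is zero.

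Now let $\cC'$ be any component of $\cC$, and put $K'=\kk(\cC')$. The above holds for $t$ in a dense open subset of $T$, so on $\cC'$ we have
$$
\sum_{j=1}^N(a^*f_j)^p\,b^*s_j=0.
$$
Subtract the pull-back of \eqref{relation} by $b$. The first terms cancel, and we are left with
\begin{equation}\label{shorter}
\sum_{j=2}^N\bigl(a^*f_j-b^*f_j\bigr)^p\,b^*s_j=0.
\end{equation}
The morphism $b$ is smooth on a dense open subset of $\cC'$, so the extension $b^*\colon K\to K'$ is separable. By Mac Lane's criterion \cite[\S26]{matsumura}, the fields $b^*K$ and $(K')^p$ are linearly disjoint over $b^*(K^p)$. Hence $b^*s_2,\dots,b^*s_N$ are independent over $(K')^p$, and \eqref{shorter} gives $a^*f_j=b^*f_j$ on $\cC'$ for all $j$.

By Lemma \ref{invariant} all the $f_j$ are constant. Then \eqref{relation} is a non-trivial linear relation over $\kk$ among members of a basis, a contradiction.
\end{proof}

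\begin{proposition}\label{volume}
Let $L$ be a nef line bundle on a complex projective variety $F$ of dimension $d$. If $F$ carries a connecting pointed family of multiplicity $m$ and $L$-degree $\delta$, then
$$
\frac\delta m\ge\left(\frac{L^d}{d!}\right)^{1/d}.
$$
\end{proposition}

\begin{proof}
By generic smoothness there are an integer $r$ and a point $z\in Z_r$ at which $(u,v)\colon Z_r\to F\times F$ is smooth. We spread out $F$, $L$, the family and $z$ over a finitely generated subring $R\subset\CC$, see \cite[\S\S8, 9 and 17.7]{ega}. After enlarging $R$ we may assume that
\begin{itemize}
\item the model of $F$ is flat and projective over $R$, with geometrically integral fibres;
\item over each geometric point of $\operatorname{Spec}R$, the model of the family is a pointed family of multiplicity $m$ and $L$-degree $\delta$;
\item $z$ extends to a section of the model of $Z_r$ along which $(u,v)$ is smooth.
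\end{itemize}
By the last condition, the family over each geometric point is connecting.

For every sufficiently large prime $p$, the scheme $\operatorname{Spec}R$ has a geometric point of characteristic $p$. Let $(F_p,L_p)$ be the fibre over such a point. Fix a real number $\tau>\delta/m$ and put $k=\lfloor p/\tau\rfloor$, so that $k\delta<pm$. Upper semicontinuity and Theorem \ref{frobenius} give
$$
h^0(F,kL)\le h^0(F_p,kL_p)\le p^d.
$$
Since $L$ is nef, we have $h^0(F,kL)=(L^d)k^d/d!+O(k^{d-1})$ by \cite[Corollary 1.4.41]{pag}. Dividing by $k^d$ and letting $p\to\infty$ we obtain $L^d/d!\le\tau^d$. Finally let $\tau$ tend to $\delta/m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The set
$$
\Sigma:=\{(j/d!)^{1/d}:\ j\in\ZZ_{\ge0},\ 1\le d\le n\}
$$
has finitely many elements in each bounded interval. We can therefore choose a pointed family on $X$, of multiplicity $m$ and $L$-degree $\delta$, such that no $\xi\in\Sigma$ satisfies $\lambda(L)<\xi\le\delta/m$.

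Let $F$ be a fibre of the fibration given by Lemma \ref{quotient}, and put $d=\dim F$. The number $(L^d\cdot F/d!)^{1/d}$ belongs to $\Sigma$, and it is at most $\delta/m$ by Proposition \ref{volume}. It is therefore at most $\lambda(L)$. The first inequality in \eqref{main inequality} now follows from Lemma \ref{countable}. The second one is \eqref{upper}, applied to the fibre through $x$.
\end{proof}

\section{Optimality and other consequences}\label{other}

\subsection{Quotients of hyperelliptic Jacobians}
Lazarsfeld \cite{laz96} observed that the principal polarization of a hyperelliptic Jacobian has Seshadri constant less than $2$ in every genus. We combine this phenomenon with a lower bound for the degrees of all subvarieties, and we use an isogeny to lower the constant $2$.

\begin{theorem}\label{optimal}
For every $n\ge2$ there are an abelian variety $A$ of dimension $n$ and an ample line bundle $L$ on $A$ with the following properties.
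\begin{enumerate}
\item Every subvariety $V\subset A$ of dimension $d\ge1$ satisfies $L^d\cdot V\ge(L^n)^{d/n}$.
\item For every $x\in A$ we have $\eps(L;x)<(e\log2)\,(L^n/n!)^{1/n}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $C$ be a very general hyperelliptic curve of genus $n$, with Weierstrass points $w_1,\dots,w_{2n+2}$ and Jacobian $(J,\theta)$. Let $\iota\colon C\to J$ be the Abel--Jacobi map based at $w_1$. Then $\deg\iota^*\theta=n$, and the points $\iota(w_j)$ are $2$-torsion.

Put $m:=\lceil n/\log2\rceil\le2n+2$. Let $G\subset J$ be the subgroup generated by $\iota(w_2),\dots,\iota(w_m)$, so that
$$|G|\le2^{m-1}<e^n.$$
Let $q\colon J\to A:=J/G$ be the quotient. Multiplication by $2$ on $J$ factors as $q'\circ q$ for an isogeny $q'\colon A\to J$, and we set $L:=q'^*\theta$. Then $L$ is ample and $q^*L\equiv4\theta$.

\medskip
We first prove (2). We have $L^n=4^nn!/|G|$, hence $(L^n/n!)^{1/n}>4/e$. The map $q\circ\iota\colon C\to A$ has $L$-degree $4n$ and sends $w_1,\dots,w_m$ to the origin. If it has degree $k$ onto its image $\bar C$, then $L\cdot\bar C=4n/k$ and $\mult_0\bar C\ge m/k$. Translating $\bar C$, we obtain for every $x\in A$
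$$
\eps(L;x)\le\frac{4n}m\le4\log2<(e\log2)\left(\frac{L^n}{n!}\right)^{1/n}.
$$

We now prove (1). Since $C$ is very general, a subvariety of $J$ spreads out over a generically finite cover of the parameter space of hyperelliptic curves. Its class is therefore fixed by a subgroup of finite index of the monodromy group. By A'Campo \cite{acampo}, the monodromy group has finite index in $\operatorname{Sp}_{2n}(\ZZ)$. Such subgroups are Zariski dense in $\operatorname{Sp}_{2n}$, and the invariants of $\operatorname{Sp}_{2n}$ in $\bigwedge^*H^1(J,\mathbb Q)$ are spanned by the powers of $\theta$. As $q^*$ is an isomorphism on rational cohomology, it follows that $[V]=c\,L^{n-d}$ for some rational number $c>0$.

Choose a basis $\xi_1,\eta_1,\dots,\xi_n,\eta_n$ of $H^1(A,\ZZ)$ such that
$$
c_1(L)=\sum_{i=1}^n\ell_i\,\omega_i,\qquad\omega_i:=\xi_i\wedge\eta_i,
$$
with positive integers $\ell_i$. Then $\int_A\omega_1\cdots\omega_n=1$ and $L^n=n!\,\ell_1\cdots\ell_n$. For $I\subset\{1,\dots,n\}$ write $\omega_I=\prod_{i\in I}\omega_i$ and $\ell_I=\prod_{i\in I}\ell_i$. If $|I|=d$, the integer
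$$
\int_V\omega_I=c\,(n-d)!\prod_{i\notin I}\ell_i
$$
is positive, so it is at least $1$. By the inequality between arithmetic and geometric means,
$$
L^d\cdot V=d!\sum_{|I|=d}\ell_I\int_V\omega_I\ \ge\ d!\sum_{|I|=d}\ell_I\ \ge\ \frac{n!}{(n-d)!}\,(\ell_1\cdots\ell_n)^{d/n}.
$$
The number $n!/(n-d)!$ is the product of the $d$ largest factors of $n!$, so it is at least $(n!)^{d/n}$. This gives (1).
\end{proof}

\begin{corollary}\label{cn}
For every $n\ge2$, the constant of Definition \ref{def cn} satisfies
$$
\frac1{\sqrt[n]{n!}}\le c_n\le\frac{e\log2}{\sqrt[n]{n!}}.
$$
\end{corollary}

\begin{proof}
The lower bound follows from Corollary \ref{criterion}, because $d!\le(n!)^{d/n}$ for $d\le n$. The upper bound follows from Theorem \ref{optimal}, with $\cB=\emptyset$ and $\alpha=(L^n)^{1/n}$.
\end{proof}

\begin{remark}
On the variety $A$, the ample real class $L':=L/(L^n)^{1/n}$ has degree at least $1$ on every subvariety, while $\eps(L';x)=O(1/n)$ at every point. So the analogue of Conjecture \ref{conj} for real classes with this property fails, and it still fails if $1$ is replaced by any positive constant independent of $n$.
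\end{remark}

\subsection{Seshadri-exceptional fibrations}
Let $L$ be ample. We call a fibration of relative dimension $d$ \emph{Seshadri-exceptional} if its fibres satisfy $(L^d\cdot F)^{1/d}<(L^n)^{1/n}$, which forces $d<n$. Let $h_n$ be the largest number with the following property: every polarized variety $(X,L)$ of dimension $n$ such that $\eps(L;x)<h_n(L^n)^{1/n}$ for very general $x$ has a Seshadri-exceptional fibration. Thresholds of this kind were first obtained in \cite{nak03,hk}. For surfaces, the threshold $\sqrt3/2$ of \cite{hk} is better than the lower bound below.

\begin{corollary}\label{hn}
For every $n\ge2$ we have
$$
\frac1{\sqrt[n]{n!}}\le h_n\le\frac{e\log2}{\sqrt[n]{n!}}.
$$
\end{corollary}

\begin{proof}
If $\eps(L;x)<(L^n/n!)^{1/n}$ for very general $x$, the fibration of Theorem \ref{main} satisfies
$$
(L^d\cdot F)^{1/d}\le(d!)^{1/d}\,\eps(L;x)<(L^n)^{1/n}.
$$
This proves the lower bound. The variety of Theorem \ref{optimal} has no Seshadri-exceptional fibration by (1), so (2) gives the upper bound.
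\end{proof}

\subsection{Jets of adjoint linear systems}
On a smooth projective variety with $L$ nef and big, $K_X+kL$ generates $s$-jets at $x$ whenever $k\,\eps(L;x)>n+s$, by \cite[Proposition 1.3]{ekl}. Generation of $s$-jets is an open condition on $x$. Corollary \ref{bound} therefore lowers the coefficient of $s$ in the bound $k\ge n(n+s)$ of \cite{ekl}.

\begin{corollary}
Let $L$ be a nef and big line bundle on a smooth complex projective variety $X$ of dimension $n$, and let $s\ge0$. If $k>(n+s)\sqrt[n]{n!}$, then $K_X+kL$ generates $s$-jets at a general point of $X$.
\end{corollary}

\end{document}
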